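\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Integral invariants of amenable covering spaces]
{Approximating integral invariants of amenable covering spaces:
torsion, regulators and determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Approximation theorems, amenable groups, torsion in homology,
entropy, determinant class}

\begin{abstract}
We prove that the torsion in the homology of a regular exhaustion of an
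amenable covering space has an exponential growth rate, equal to the entropy
of the torsion in the homology of the covering. The regulators also have a
growth rate, which we identify whenever the corresponding $L^2$ Betti number
vanishes. Finally, we show that the determinant class condition is the only
restriction on how slowly the spectral density of an amenable covering can
decay at zero. This proves a conjecture of Grabowski.
\end{abstract}
\maketitle

\section*{Introduction}

Throughout, $\pi$ is an infinite amenable group acting freely and simplicially,
with finite quotient, on a connected simplicial complex $Y$. Fix a finite
subcomplex $\mathcal F$ which is a fundamental domain. Fix also a
\emph{F\o lner sequence}, that is, nonempty finite sets $\Phi_m\subset\pi$ with
$$
|\Phi_m g\,\triangle\,\Phi_m|=o(N_m)\quad\text{for every }g\in\pi,
\qquad N_m=|\Phi_m|.
$$
We call the sequence of subcomplexes $Y_m=\bigcup_{g\in\Phi_m}g\mathcal F$ a
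\emph{regular exhaustion}. We shall never need the $Y_m$ to be nested. The
topological boundary of $Y_m$ in $Y$ is written $\partial Y_m$, and homology
has integer coefficients.

Dodziuk and Mathai \cite{DM} proved that the ranks of $H_j(Y_m)$ and
$H_j(Y_m,\partial Y_m)$, divided by $N_m$, converge to the $L^2$ Betti number
$b^j_{(2)}(Y:\pi)$. They also proved that $Y$ is of determinant class. We
strengthen both theorems.

Two other basic invariants of $H_j(Y_m)$ are the order of its torsion subgroup
and its \emph{regulator} $R_j(Y_m)$. The latter is the covolume of
$H_j(Y_m)/\tors$ in the Euclidean space of harmonic $j$-chains. To describe
their growth we use the \emph{entropy} of a countable $\Z\pi$-module $M$,
$$
h(M)=\sup_{D}\,\lim_{m\to\infty}\frac1{N_m}
\log\Big|\sum_{g\in\Phi_m}gD\Big| .
$$
Here $D$ runs over the finite subsets of $M$ containing $0$, and the sum is a
sumset. Our first main result is

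\begin{theorem}[Integral Approximation Theorem]\label{A}
For every regular exhaustion and every $j\ge0$ the following hold.
\begin{itemize}
\item[(1)] With $\tors$ denoting the subgroup of elements of finite order,
$$
\lim_{m\to\infty}\frac{\log|\tors H_j(Y_m)|}{N_m}
=\lim_{m\to\infty}\frac{\log|\tors H_j(Y_m,\partial Y_m)|}{N_m}
=h\big(\tors H_j(Y)\big).
$$
\item[(2)] The limit $r_j=\lim_{m\to\infty}N_m^{-1}\log R_j(Y_m)$ exists, is
finite, and does not depend on the exhaustion. If $b^j_{(2)}(Y:\pi)=0$, then
$$
r_j=-h\big(H_j(Y)/\tors H_j(Y)\big).
$$
\end{itemize}
\end{theorem}

\noindent{\bf Remarks.} The hypothesis in the last assertion is needed. If $Y$
is a graph, subdividing all edges raises $r_1$ by
$\frac12b^1_{(2)}(Y:\pi)\log2$ and does not change the homology.

Elek \cite{El} extended the approximation of Betti numbers to arbitrary fields,
but this gives no upper bound for the order of the torsion. Kar, Kropholler and
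Nikolov \cite{KKN} proved subexponential growth of torsion in finite quotients
of a simply connected $Y$ with $H_j(Y)=0$. The closest earlier result is the
formula of Li and Thom \cite{LT}, which expresses the $L^2$ torsion as
$\sum(-1)^jh(H_j(Y))$ when all $L^2$ Betti numbers vanish. Theorem \ref{A}
recovers each term of that sum separately from the $Y_m$. It also leads to a
formula that needs no vanishing hypothesis (Corollary \ref{cor}).

Part (2) depends on the convergence of determinants. We write ${\det}'$ for the
product of the nonzero singular values, and ${\det}'_\pi$ for the modified
Fuglede--Kadison determinant. Let $\Delta_j$ be the Laplacian of $Y$, and
$\Delta_j^{(m)}$ that of $Y_m$ or of $(Y_m,\partial Y_m)$.

\begin{theorem}[Determinant Approximation Theorem]\label{B}
Let $A$ be a matrix over $\C\pi$ with algebraic coefficients, and let $A_m$ be
its restriction to the vectors supported on $\Phi_m$. Then
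$$
\lim_{m\to\infty}\frac{\log{\det}'A_m}{N_m}=\log{\det}'_\pi A>-\infty .
$$
Likewise $N_m^{-1}\log{\det}'\Delta_j^{(m)}\to\log{\det}'_\pi\Delta_j$ for both
boundary conditions. With transcendental coefficients the first assertion can
fail, even for $\pi=\Z$ and a matrix with a spectral gap at zero.
\end{theorem}

The assertion about Laplacians was announced in 2000 in a preprint of Dodziuk,
Mathai and Yates \cite{DMY}. We know of no published version and do not use the
preprint, but we claim no priority for that statement. For injective $A$ the
convergence follows from \cite[Theorem 1.4]{LT}, for all complex coefficients.
So it is the presence of a kernel that makes arithmetic necessary. The
analogous statement for finite quotients of $\pi$ was recently disproved by
Kammeyer \cite{Ka}.

Now let $F$ be the spectral density function of $\Delta_j$. The determinant
class condition says that $(F(\lambda)-F(0))/\lambda$ is integrable near $0$,
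and it implies $F(\lambda)-F(0)=o(1/|\log\lambda|)$. For each $\delta>0$,
Grabowski \cite{Gr} constructed an example with decay no faster than
$|\log\lambda|^{-1-\delta}$. He conjectured that the bound $o(1/|\log\lambda|)$
is optimal. Our last theorem determines exactly which lower bounds occur.

\begin{theorem}[Optimal Determinant Class Theorem]\label{Cthm}
For a nondecreasing function $\varphi:(0,1]\to[0,\infty)$ the following are
equivalent.
\begin{itemize}
\item[(1)] $\int_0^1\varphi(\lambda)\,d\lambda/\lambda<\infty$.
\item[(2)] There are $\pi$, $Y$ and $j$ as above such that
$F(\lambda)-F(0)\ge\varphi(\lambda)$ for all sufficiently small $\lambda>0$.
\end{itemize}
In {\rm(2)} one can take $\pi$ solvable of derived length at most three.
\end{theorem}

We do not settle the conjecture, discussed in \cite{DM}, that every normal
covering of a finite complex is of determinant class. It holds for sofic groups
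\cite{ES}. The recent counterexample \cite{OA} to the stronger inequality
${\det}'_\pi\ge1$ has positive determinant, and so does not decide it.

Section 1 collects facts about lattices and amenable groups. Section 2 contains
the main technical theorem. Its starting point is that the logarithmic covolume
of a lattice of boundaries is subadditive, because integral lattices have
covolume at least one. In Section 3 we deduce Theorem \ref{A} and the positive
part of Theorem \ref{B}. Section 4 gives the examples that complete the proofs
of Theorems \ref{B} and \ref{Cthm}.

\section{Preliminaries}

For a set $S$, we give $\Z[S]$ the inner product for which $S$ is orthonormal.
Put $[n]=\{1,\dots,n\}$, $V=\pi\times[n]$ and $W=\pi\times[n']$, with $\pi$
acting on the left. A matrix over $\Z\pi$ is an equivariant homomorphism
$A:\Z[V]\to\Z[W]$, and similarly over $\C\pi$. It extends to a bounded operator
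on $\ell^2(V)$, and we fix $K\ge\max(1,\|A\|)$. If $\nu$ is the spectral measure
of $|A|$ for the von Neumann trace $\Tr_\pi$, then
$$
\log{\det}'_\pi A=\int_{(0,K]}\log x\,d\nu(x).
$$
For finite $S\subset V$, let $A_S$ be the restriction of $A$ to the vectors
supported on $S$. The target is not truncated. A sequence of finite sets
$S_m\subset V$ is \emph{admissible} if
$|S_m\,\triangle\,(\Phi_m\times[n])|=o(N_m)$.

Both boundary conditions fit this framework. Choose an oriented representative
in $\mathcal F$ for each orbit of simplices. The $j$-simplices of $Y_m$ form an
admissible sequence $S_m$, and the boundary operator of $Y_m$ is
$(\partial_j)_{S_m}$. The $j$-simplices of $Y_m$ not in $\partial Y_m$ form an
admissible sequence $S'_m$. Every simplex having one of them as a face again
lies in $Y_m$ and not in $\partial Y_m$. Hence the coboundary operator of
$(Y_m,\partial Y_m)$ is $(d_j)_{S'_m}$, where $d_j=\partial_{j+1}^*$.

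\subsection{Lattices}
For a discrete subgroup $L$ of a Euclidean space, $\vol L$ is its covolume in
its real span $\R L$, with $\vol0=1$. The next lemma is classical; compare
\cite{Gy}.

\begin{lemma}\label{lat}
Let $L,L'$ be finitely generated subgroups of $\Z[W]$, and let $P$ be the
orthogonal projection onto $L^\perp$.
\begin{itemize}
\item[(1)] $\vol L\ge1$.
\item[(2)] If $L\subset L'$, then
$\vol L'=\vol L\cdot\vol(PL')/[L'\cap\R L:L]$.
\item[(3)] $\vol(L+L')\le\vol L\cdot\vol L'$, with equality if $L\perp L'$.
\item[(4)] If $L'$ is generated by $L$ and by vectors of length at most $K$,
then $\vol L'\le K^{\rk L'-\rk L}\vol L$.
\end{itemize}
\end{lemma}

\begin{proof}
A Gram determinant of independent integer vectors is a positive integer, which
is (1). For (2), extend a basis of $L'\cap\R L$ to a basis of $L'$. For (3), let
$P_0$ be the projection onto $(L'\cap\R L)^\perp$. The contraction $P$ maps
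$P_0L'$ bijectively onto $PL'$. So $\vol PL'\le\vol P_0L'\le\vol L'$ by (1) and
(2). Now apply (2) to $L\subset L+L'$. In (4), $PL'$ has a subgroup of finite
index with a basis of vectors of length at most $K$, so Hadamard's inequality
and (2) apply.
\end{proof}

Write $Z_S=\ker A\cap\Z[S]$. By (2), the projection of $\Z[S]$ to $Z_S^\perp$
has covolume $1/\vol Z_S$. Therefore, for an integral matrix $A$,
\begin{equation}\label{detvol}
{\det}'A_S=\vol Z_S\cdot\vol(A\Z[S]).
\end{equation}

\subsection{Amenable groups}
A finite set $\Phi\subset\pi$ is $(Q,\delta)$-invariant if
$|\Phi Q\,\triangle\,\Phi|\le\delta|\Phi|$. Since $\pi$ is countable, a function
of $\Phi$ that tends to the same limit along all F\o lner sequences is close to
that limit on all sufficiently invariant sets. We use the following published
results, interchanging left and right where necessary.

\smallskip
(OW) \emph{The Ornstein--Weiss lemma}, in the form \cite[Theorem 1.1]{CCK}.
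Suppose that a real function on the finite subsets of $\pi$ satisfies
$u(g\Phi)=u(\Phi)$ and $u(\Phi\cup\Phi')\le u(\Phi)+u(\Phi')$ for all $\Phi$ and
$\Phi'$. Then $u(\Phi_m)/N_m$ has a finite limit, independent of the F\o lner
sequence. No monotonicity is assumed.

\smallskip
(T) \emph{Tilings} \cite[Theorem 4.3]{DHZ}. For every finite $Q$ and every
$\delta>0$, the group $\pi$ is a disjoint union of left translates of finitely
many $(Q,\delta)$-invariant finite sets, each containing $e$.

\smallskip
(E) \emph{Entropy.} The number $h(M)$ is the topological entropy of the action
on the dual group of $M$ \cite[Section 4]{LT}. It is additive in short exact
sequences \cite{Li}. If a square matrix $A$ over $\Z\pi$ is injective on
$\ell^2(V)$, then $h(\Z[V]/A\Z[V])=\log{\det}'_\pi A$ \cite[Theorem 1.2]{LT}.

\smallskip
Fact (E) is used only to identify $r_j$. If $M$ is a torsion group, it suffices
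to use finite subgroups $D$ in the definition of $h(M)$.

\section{Main Technical Theorem}

In this section $A$ is a matrix over $\Z\pi$. Put $\Lambda=A\Z[V]$ and
$M=\Z[W]/\Lambda$. For finite $S\subset V$ put $\Lambda_S=A\Z[S]$ and
$E_S=\R\Lambda_S$, and define
$$
v_0(S)=\log\vol\Lambda_S,\quad v_1(S)=\log\vol(E_S\cap\Lambda),\quad
v_2(S)=\log\vol(E_S\cap\Z[W]).
$$
The torsion subgroup of $\Z[W]/\Lambda_S$ is $G_S=(E_S\cap\Z[W])/\Lambda_S$. Let
$I_S$ be its image in $M$. Then
\begin{equation}\label{orders}
\log|G_S|=v_0(S)-v_2(S),\qquad\log|I_S|=v_1(S)-v_2(S).
\end{equation}
We write $G[q]$ for the subgroup of $G$ killed by $q$.

\begin{theorem}\label{tech}
There are numbers $\theta_0,\theta_1,\theta_2$, depending only on $A$, such that
the following hold for every F\o lner sequence and every admissible sequence
$S_m$.
\begin{itemize}
\item[(1)] $v_i(S_m)/N_m\to\theta_i$, and $\theta_0=\theta_1$.
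\item[(2)] For every $\eta>0$ there is $s\in(0,1)$ such that, for all large $m$,
$$
\sum_\sigma\log^+(s/\sigma)\le\eta N_m .
$$
The sum is over the nonzero singular values of $A_{S_m}$, with multiplicity.
\item[(3)] $N_m^{-1}\log|G_{S_m}|\to\theta_0-\theta_2=h(\tors M)$. For every
$\eta>0$ there is an integer $q\ge1$ such that
$\log|G_{S_m}[q]|\ge(\theta_0-\theta_2-\eta)N_m$ for all large $m$.
\end{itemize}
\end{theorem}

The proof needs two lemmas.

\begin{lemma}\label{sub}
Each $v_i$ is $\pi$-invariant and subadditive, and $0\le v_i(S)\le|S|\log K$.
The limits in Theorem \ref{tech}{\rm(1)} exist and depend only on $A$.
\end{lemma}

\begin{proof}
Invariance is clear, and the bounds follow from Lemma \ref{lat}. For each $i$,
the sum of the lattices attached to $S$ and $S'$ has finite index in the lattice
attached to $S\cup S'$. So Lemma \ref{lat}(3) gives
$v_i(S\cup S')\le v_i(S)+v_i(S')$. By (OW), $v_i(\Phi_m\times[n])/N_m$ has a
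limit $\theta_i$ independent of the F\o lner sequence.

For admissible $S_m$ there are sets $\Phi_m^-\subset\Phi_m\subset\Phi_m^+$ with
$|\Phi_m^+\setminus\Phi_m^-|=o(N_m)$ and
$\Phi_m^-\times[n]\subset S_m\subset\Phi_m^+\times[n]$. Both $\Phi_m^-$ and
$\Phi_m^+$ are F\o lner sequences, and subadditivity gives
$$
v_i(\Phi_m^+\times[n])-o(N_m)\le v_i(S_m)\le v_i(\Phi_m^-\times[n])+o(N_m).
\qedhere
$$
\end{proof}

\begin{lemma}\label{tile}
Let $u_1,\dots,u_k$ be $\pi$-invariant functions of finite subsets of $V$, such
that $u_i(S_m)/N_m\to\bar u_i\in\R$ for all F\o lner sequences and all
admissible sequences. Let $\eps>0$. There is a finite family $\mathcal U$ of
finite subsets of $V$ with the following property. For $S_m$ admissible and $m$
large, $S_m$ contains a disjoint union $T_m$ of \emph{pieces} $gU$, with
$g\in\Phi_m$ and $U\in\mathcal U$, such that
\begin{itemize}
\item[(a)] the lattices $\Lambda_{gU}$ of different pieces have disjoint supports;
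\item[(b)] $|S_m\setminus T_m|\le\eps N_m$;
\item[(c)] $\big|\sum_{\rm pieces}u_i(gU)-\bar u_iN_m\big|\le\eps N_m$ for each $i$;
\item[(d)] $E_{gU}\cap\Lambda\subset\Lambda_{S_m}$ for each piece.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a finite set $Q\ni e$ such that all the vectors $A(e,i)$ are supported in
$Q\times[n']$. For finite $\Psi\subset\pi$ put
$\Psi^\circ=\{g\in\Psi:gQ\subset\Psi\}$ and $U_\Psi=\Psi^\circ\times[n]$. As
$\Psi$ runs through a F\o lner sequence, $U_\Psi$ is admissible. So (T) provides
a tiling of $\pi$ whose finitely many shapes $\Psi$ satisfy
$$
n|\Psi\setminus\Psi^\circ|\le\tfrac\eps2|\Psi|,\qquad
\big|u_i(U_\Psi)-\bar u_i|\Psi|\big|\le\tfrac\eps2|\Psi| .
$$
Let $\mathcal U$ consist of these $U_\Psi$. Since $E_{U_\Psi}\cap\Lambda$ is
finitely generated, it lies in $\Lambda_{\Psi^+\times[n]}$ for some finite
$\Psi^+\supset\Psi$.

Let $\Phi_m^-$ be as in the previous proof. Keep the tiles $g\Psi$ with
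$g\Psi^+\subset\Phi_m^-$, and take the corresponding $gU_\Psi$ as pieces. A point
$\gamma\in\Phi_m^-$ is covered by these tiles if
$\gamma\Psi^{-1}\Psi^+\subset\Phi_m^-$ for all shapes. Hence they cover all but
$o(N_m)$ points of $\Phi_m$. This gives (b) and (c). Property (d) holds by the
choice of $\Psi^+$. Property (a) holds because $\Lambda_{gU_\Psi}$ is supported
in $g\Psi\times[n']$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Fix $\eps>0$ and apply Lemma \ref{tile} to $v_0,v_1,v_2$. Take $m$ large, and
write $S=S_m$, $T=T_m$, $N=N_m$. We may assume
$v_i(S)\ge(\theta_i-\eps)N$. By (c) and subadditivity,
$v_i(T)\le(\theta_i+\eps)N$.

\smallskip
(1) Clearly $\theta_1\le\theta_0$. By (d), $\Lambda_S$ is the sum of
$\Lambda_{S\setminus T}$ and the lattices $E_{gU}\cap\Lambda$ of the pieces.
Lemma \ref{lat}(3) gives $v_0(S)\le(\theta_1+\eps+\eps\log K)N$. As $\eps$ is
arbitrary, $\theta_0\le\theta_1$.

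\smallskip
(2) Let $s_0\in(0,1]$ be a lower bound for the nonzero singular values of the
finitely many $A_U$, $U\in\mathcal U$. By (a), it is also a lower bound for those
of $A_T$. Choose $B\subset S\setminus T$ so that the vectors $Ab$, $b\in B$, form
a basis of $E_S/E_T$. Let $X$ be the orthogonal complement of $\ker A_T$ in
$\R[T]$. Then $A$ maps $X\oplus\R[B]$ bijectively onto
$E_S=E_T\oplus(E_S\ominus E_T)$, with block matrix
$$
\begin{pmatrix}A_0&A_1\\0&A_2\end{pmatrix}
=J\begin{pmatrix}A_0&A_1\\0&K\end{pmatrix},\qquad
J=\begin{pmatrix}1&0\\0&A_2/K\end{pmatrix}.
$$
Here $\|A_0^{-1}\|\le1/s_0$ and $\|A_1\|,\|A_2\|\le K$. So $J$ is a contraction,
and the inverse of the second factor has norm at most $3/s_0$. Put $s=s_0/3$.
Since $X\oplus\R[B]\subset\R[S]$, we obtain
$$
A_SA_S^*\ge s^2JJ^*\quad\text{on }E_S .
$$
Comparing eigenvalues in increasing order gives
$$
\sum_\sigma\log^+(s/\sigma)\le-\log|\det J|=|B|\log K-\log|\det A_2| .
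$$
The lattice $\Lambda_{T\cup B}$ has finite index in $\Lambda_S$. By Lemma
\ref{lat}(2),
$$
|\det A_2|=\frac{\vol\Lambda_{T\cup B}}{\vol\Lambda_T}
\ge\frac{\vol\Lambda_S}{\vol\Lambda_T}\ge e^{-2\eps N}.
$$
The sum is therefore at most $(2+\log K)\eps N$. Since $s$ does not depend on
$m$, this proves (2).

\smallskip
(3) Put $\tau=\theta_0-\theta_2=\theta_1-\theta_2$. By (\ref{orders}), both
$N_m^{-1}\log|G_{S_m}|$ and $N_m^{-1}\log|I_{S_m}|$ tend to $\tau$.

A finite subgroup $D$ of $M$ lies in $I_{Q\times[n]}$ for some finite $Q\ni e$.
Then $\sum_{g\in\Phi_m}gD\subset I_{\Phi_mQ\times[n]}$, and the sets
$\Phi_mQ\times[n]$ are admissible. Hence $h(\tors M)\le\tau$.

Conversely, subadditivity gives $v_1(T)\ge v_1(S)-\eps N\log K$, so that
\begin{equation}\label{IT}
\log|I_T|\ge\big(\tau-(2+\log K)\eps\big)N .
\end{equation}
By (a), $G_T$ is the direct sum of the groups $G_{gU}$ of the pieces. Hence
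$I_T\subset\sum_{g\in\Phi_m}gD$ for the finite subgroup
$D=\sum_{U\in\mathcal U}I_U$, which does not depend on $m$. By (\ref{IT}),
$h(\tors M)\ge\tau$.

Finally, $G_T$ is killed by $q=\prod_{U\in\mathcal U}|G_U|$. Its image in $G_S$
lies in $G_S[q]$ and maps onto $I_T$. So $|G_S[q]|\ge|I_T|$, and (\ref{IT})
finishes the proof.
\end{proof}

\section{Proofs of the main theorems}

We begin with determinants, since they are needed for the regulators.

\begin{theorem}\label{detconv}
If $A$ has algebraic coefficients and $S_m$ is admissible, then
$$
\frac{\rk A_{S_m}}{N_m}\to\dim_\pi\overline{\im A},\qquad
\frac{\log{\det}'A_{S_m}}{N_m}\to\log{\det}'_\pi A>-\infty .
$$
\end{theorem}

\begin{proof}
We first check that Theorem \ref{tech}(2) holds for $A$. After multiplication by
a positive integer, the coefficients lie in the ring of integers of a number
field of degree $d$. Replace each coefficient by its multiplication matrix in an
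integral basis. This produces a matrix $\widehat A$ over $\Z\pi$. One fixed
element of $GL_d(\C)$ diagonalizes all the multiplication matrices. It transforms
$\widehat A_{S\times[d]}$ into the direct sum of the Galois conjugates of $A_S$,
and changes singular values by a factor bounded independently of $S$. So the
estimate for $\widehat A$ gives the estimate for $A$, with a smaller $s$.

Let $\nu_m$ be the counting measure of all eigenvalues of $|A_{S_m}|$, divided by
$N_m$. For fixed $k$, the diagonal entries of $(A_{S_m}^*A_{S_m})^k$ and of
$(A^*A)^k$ agree at all but $o(N_m)$ points of $S_m$. Hence $\nu_m\to\nu$ weakly,
as in \cite[Lemma 2.3]{DM}.

Fix $\eta>0$ and let $s$ be as in Theorem \ref{tech}(2). For $0<t<s$ and large
$m$,
\begin{equation}\label{tail}
\nu_m((0,t))\le\frac{\eta}{\log(s/t)} .
\end{equation}
Weak convergence gives $\limsup\nu_m(\{0\})\le\nu(\{0\})\le\liminf\nu_m([0,t))$.
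Letting $t\to0$ in (\ref{tail}), we find $\nu_m(\{0\})\to\nu(\{0\})$. This is the
statement about ranks.

It follows that the restrictions $\nu_m'$ of $\nu_m$ to $(0,K]$ converge weakly
on $[0,K]$ to the restriction $\nu'$ of $\nu$. Write
$$
\log x=\log\max(x,s)-\log^+(s/x).
$$
The first term is continuous on $[0,K]$. The function $\log^+(s/x)$ is
nonnegative and lower semicontinuous. Its $\nu_m'$-integral is at most $\eta$ for
large $m$, hence so is its $\nu'$-integral. Thus $\int\log x\,d\nu'$ is finite,
and
$$
\limsup_{m\to\infty}\Big|\int\log x\,d\nu_m'-\int\log x\,d\nu'\Big|\le\eta .
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, positive part]
The first assertion is a special case of Theorem \ref{detconv}. By the Hodge
decomposition, the nonzero eigenvalues of $\Delta_j^{(m)}$ are the squares of the
nonzero singular values of the two adjacent differentials. The corresponding
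statement holds for the spectral measure of $\Delta_j$. Apply Theorem
\ref{detconv} to $\partial_j$ and $\partial_{j+1}$ in the absolute case, and to
$d_{j-1}$ and $d_j$ in the relative case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}{\rm(1)}]
In a chain complex of free abelian groups, $\tors H_j$ is the torsion subgroup of
the cokernel of $\partial_{j+1}$. So Theorem \ref{tech}(3) for $A=\partial_{j+1}$
shows that the absolute limit is $\tau=h(\tors H_j(Y))$. Transposition preserves
elementary divisors. So the same theorem for $A=d_j$ shows that the relative
limit exists. Call it $\tau'$.

Let $G$ be the torsion subgroup of the cokernel of a finite integer matrix of
rank $r$. By the Smith normal form, $|G[q]|$ is $q^r$ divided by the order of the
image of the matrix modulo $q$. Deleting one row or column therefore changes
$|G[q]|$ by a factor between $1/q$ and $q$. The relative boundary matrix is
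obtained from the absolute one by deleting $o(N_m)$ rows and columns. Hence, for
each fixed $q$,
$$
\log\big|H_j(Y_m)[q]\big|-\log\big|H_j(Y_m,\partial Y_m)[q]\big|=o(N_m).
$$
The last assertion of Theorem \ref{tech}(3) now gives $\tau'\ge\tau-\eta$ and
$\tau\ge\tau'-\eta$ for every $\eta>0$.
\end{proof}

For the regulators we attach two numbers to a finitely generated submodule
$L\subset\Z[W]$. Choose a matrix $A$ with image $L$, and put
$$
\dim L=\dim_\pi\overline{\im A},\qquad\theta(L)=\theta_0(A).
$$
The first inequality in the next lemma, applied with $L=L'$, shows that
$\theta(L)$ does not depend on $A$.

\begin{lemma}\label{ent}
If $L\subset L'$ are finitely generated submodules of $\Z[W]$ with
$\dim L=\dim L'$, then
$$
0\le h(L'/L)\le\theta(L)-\theta(L').
$$
\end{lemma}

\begin{proof}
Fix finite generating sets of $L$ and $L'$, and let $D\subset L'$ be finite. Let
$L_m$ be the lattice spanned by the $\Phi_m$-translates of the generators of $L$.
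Let $L_m'$ be spanned by the $\Phi_mQ$-translates of the generators of $L'$. For
a suitable finite $Q\ni e$, the lattice $L'_m$ contains $L_m$ and
$\sum_{g\in\Phi_m}gD$ for every $m$. By Theorem \ref{detconv},
$b=\rk L_m'-\rk L_m=o(N_m)$. The elements of $\sum_{g\in\Phi_m}gD$ have bounded
coordinates and support of size $O(N_m)$. So they have length at most
$c\sqrt{N_m}$ for a constant $c$.

Let $P$ be the projection onto $L_m^\perp$. The lattice $PL_m'$ has rank $b$ and
contains $b$ independent vectors of length at most a constant $K$. Rounding
successively along their Gram--Schmidt directions shows that its Voronoi cell has
radius at most $K\sqrt b$. The unit ball of $\R^b$ has volume at most
$(2\pi e/b)^{b/2}$, where for once $\pi$ and $e$ are the usual constants.
Comparing volumes, the number of points of $PL_m'$ of length at most
$c\sqrt{N_m}$ is at most
$$
\frac{(c'N_m/b)^{b/2}}{\vol PL_m'}=\frac{e^{o(N_m)}}{\vol PL_m'}
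$$
for another constant $c'$. The numerator is read as $1$ if $b=0$. Each such point
has $[L_m'\cap\R L_m:L_m]$ preimages in $L_m'/L_m$. By Lemma \ref{lat}(2), the set
$\sum_{g\in\Phi_m}gD$ meets at most $e^{o(N_m)}\vol L_m/\vol L_m'$ classes modulo
$L$. Take logarithms and divide by $N_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}{\rm(2)}]
Write $C=C_j(Y)=\Z[V]$. Consider the submodules $Z=\ker\partial_j$,
$B=\im\partial_{j+1}$ and $B^*=\im d_{j-1}$ of $C$, and put $Z_S=Z\cap\Z[S]$. By
(\ref{detvol}) and Theorems \ref{tech} and \ref{detconv} for $\partial_j$,
$$
\frac{\log\vol Z_{S_m}}{N_m}\to\zeta:=\log{\det}'_\pi\partial_j-\theta_0(\partial_j)
$$
for every admissible sequence. By Lemma \ref{lat}(2), $R_j(Y_m)$ is the covolume
of the integral $j$-cycles of $Y_m$ divided by the covolume of the integral
points in the span of its $j$-boundaries. Hence $r_j$ exists, and
\begin{equation}\label{rj}
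r_j=\zeta-\theta_2(\partial_{j+1}).
\end{equation}

Now suppose $b^j_{(2)}(Y:\pi)=0$. We shall show that
\begin{equation}\label{hH}
h(H_j(Y))=\theta(B)-\zeta .
\end{equation}
Since $h(\tors H_j(Y))=\theta(B)-\theta_2(\partial_{j+1})$, the assertion then
follows from (\ref{rj}) and the additivity of entropy.

\smallskip
\emph{Step 1.} Let $L$ be a finitely generated module with $B\subset L\subset Z$.
Then $\dim L=\dim B$ and $L\perp B^*$. Since $\Delta_j$ is injective on
$\ell^2(V)$, all the modules in the chain
$$
\Delta_jC\subset B\oplus B^*\subset L\oplus B^*\subset C
$$
have dimension $n$. We have $\theta(C)=0$. By (\ref{detvol}) and Theorem
\ref{detconv}, $\theta(\Delta_jC)=\log{\det}'_\pi\Delta_j$.

Apply Lemma \ref{ent} to the three inclusions. The three upper bounds add up to
$\log{\det}'_\pi\Delta_j$. By (E), so do the three entropies. Hence each bound is
an equality. As $\theta$ is additive on orthogonal sums, the middle equality reads
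$h(L/B)=\theta(B)-\theta(L)$. Taking the supremum over $L$ gives
$$
h(H_j(Y))=\theta(B)-\inf_L\theta(L).
$$

\emph{Step 2.} It remains to prove that $\inf_L\theta(L)=\zeta$. Fix one such
module $L_0$ and $\eps>0$. Apply Lemma \ref{tile} to $\partial_j$, the function
$S\mapsto\log\vol Z_S$, and $S_m=\Phi_m\times[n]$. Write $T=T_m$ and $N=N_m$. By
(a), $Z_T$ is the orthogonal sum of the $Z_{gU}$. By (c),
$|\log\vol Z_T-\zeta N|\le\eps N$.

Let $L$ be generated by $L_0$ and the $Z_U$, $U\in\mathcal U$. Choose a finite
generating set of $L$ containing the standard generators of $B$ and a basis of
each $Z_U$. Let $L_m$ be the lattice spanned by its $\Phi_m$-translates. Then
$Z_T\subset L_m\subset Z$ and $N^{-1}\log\vol L_m\to\theta(L)$.

Let $P$ be the projection onto $Z_T^\perp$. Restriction of coordinates to
$V\setminus T$ has kernel exactly $Z_T$ on $L_m$, and it is unchanged by first
applying $P$. So it is a contraction mapping $PL_m$ bijectively onto an integral
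lattice. Hence $\vol PL_m\ge1$ and $\vol L_m\ge\vol Z_T$. This gives
$\theta(L)\ge\zeta-\eps$.

For the opposite bound, let $B_m$ be spanned by the $\Phi_m$-translates of the
standard generators of $B$. Their lengths are at most a constant $K\ge1$
independent of $\eps$. The lattice $B_m$ is supported on $S_m$ together with
$o(N)$ further points. Restriction to $V\setminus T$ therefore shows that
$\rk(Z_T+B_m)-\rk Z_T\le\eps N+o(N)$. Also $\rk L_m-\rk(Z_T+B_m)=o(N)$, because
$\dim L=\dim B$. Two applications of Lemma \ref{lat}(4) give
$$
\log\vol L_m\le\log\vol Z_T+\eps N\log K+o(N).
$$
Thus $\theta(L)\le\zeta+\eps(1+\log K)$.

Finally, $\theta(L_0)\ge\theta(L)$ by Lemma \ref{ent}. Since $L_0$ and $\eps$ are
arbitrary, $\inf_L\theta(L)=\zeta$, and (\ref{hH}) follows.
\end{proof}

\begin{corollary}\label{cor}
The $L^2$ torsion $\rho^{(2)}(Y)=\sum_j(-1)^{j+1}\log{\det}'_\pi\partial_j$
satisfies
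$$
\rho^{(2)}(Y)=\sum_j(-1)^j\big(h(\tors H_j(Y))-r_j\big).
$$
\end{corollary}

\begin{proof}
We have $\log{\det}'_\pi\partial_j=r_j+\theta_2(\partial_{j+1})+\theta_0(\partial_j)$
by (\ref{rj}). We also have
$\theta_0(\partial_{j+1})-\theta_2(\partial_{j+1})=h(\tors H_j(Y))$. Take the
alternating sum.
\end{proof}

\section{On the sharpness of the results}

\subsection{Transcendental coefficients}
The next example uses a Liouville-type parameter, as does L\"uck's example for
finite quotients \cite[Example 13.69]{Lu}.

\begin{proof}[Proof of Theorem \ref{B}, last assertion]
The points $z$ of the unit circle with $|1-z^k|<e^{-k^3}$ for infinitely many $k$
form a dense $G_\delta$. Choose a transcendental one. Let $\pi=\Z$. Take a source
with basis $\alpha_g,\beta_g,\gamma_g$ and a target with basis $x_g,y_g$, where
$g\in\Z$, and define
$$
A\alpha_g=x_{g+2}-zx_g,\qquad A\beta_g=y_{g+2}-y_g,\qquad
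A\gamma_g=x_{g+1}-y_{g+1}.
$$
The symbol of $AA^*$ at a point $w$ of the circle has determinant
$$
|w^2-z|^2+|w^2-1|^2+|w^2-z|^2|w^2-1|^2>0 .
$$
So $A$ has a spectral gap at zero, and ${\det}'_\pi A>0$.

For $k\ge2$ as above, put
$$
\Phi=\{-k^2,\dots,k^2\}\cup\big(2k^2+\{0,2,\dots,2k-2\}\big)
\cup\big(2k^2+\{-1,2k-1\}\big).
$$
These sets form a F\o lner sequence, and a subsequence is nested and exhausts
$\Z$. Consider the columns $\alpha_g,\beta_g$ with $g$ in the second set, and the
columns $\gamma_g$ with $g$ in the third. These $2k+2$ columns involve exactly the
$2k+2$ rows $x_g,y_g$ with $g\in2k^2+\{0,2,\dots,2k\}$. No other column indexed by
$\Phi$ involves those rows.

The nonzero entries of this square block form a single cycle. Its determinant
therefore has two terms, $\pm z^k$ and $\pm1$. It would vanish for $z=1$, since
all column sums would then be zero. So it equals $\pm(1-z^k)\ne0$, and
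$$
\log{\det}'A_{\Phi\times[3]}\le-k^3+3|\Phi|\log K .
$$
Since $|\Phi|=2k^2+k+3$, the normalized logarithms tend to $-\infty$.
\end{proof}

\subsection{Slowly decaying spectral density}
We use lamplighter projections to cut a line into random intervals, following
\cite{DS} and \cite{Gr}. Exact cancellation at roots of unity in a central
extension also underlies Kammeyer's example \cite{Ka}, where it is credited to
Boschheidgen. Here we use infinitely many central elements, whose orders
prescribe how much mass appears at each scale.

\begin{proof}[Proof of Theorem \ref{Cthm}]
The implication (2)$\Rightarrow$(1) is the determinant class theorem of \cite{DM}.
It also follows from Theorem \ref{B}, since
$\int_0^1(F(\lambda)-F(0))\,d\lambda/\lambda=\int_{(0,1]}|\log\lambda|\,dF$.
Now assume (1).

\smallskip
\emph{The parameters.} Put $\lambda_j=4^{-2^j}$ for $j\ge0$. Comparison with the
integral over $[\lambda_{j-1},\lambda_{j-2}]$ shows that the numbers
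$$
\mu_j=2^j\varphi(\lambda_{j-1})+2^{-j},\qquad j\ge1,
$$
are summable. Choose summable $\mu_j'\ge\mu_j$ with $\mu_j'/\mu_j\to\infty$, and
put $n_j=\max(2,\lfloor1/\mu_j'\rfloor)$. Then $2\le n_j\le2^j$, and
$1/n_j\ge\mu_j'$ for large $j$. Also $\sum1/n_j<\infty$, so
$\kappa=\prod_j(1-1/n_j)>0$.

\smallskip
\emph{The group.} Let $H$ be the central extension of $\bigoplus_{k\in\Z}\Z$, with
generators $a_k$, by $\bigoplus_{i\ge1}\Z/n_i$, with generators $c_i$, in which
$$
a_ka_{k+i}=c_i\,a_{k+i}a_k\qquad(k\in\Z,\ i\ge1).
$$
It is defined by a bilinear cocycle invariant under the shift of $k$. Let
$B=\bigoplus_{k\in\Z}\Z/2$ have generators $b_k$. Put
$\pi=(B\times H)\rtimes\langle t\rangle$, where $t^{-1}a_kt=a_{k+1}$ and
$t^{-1}b_kt=b_{k+1}$. This group is generated by $t$, $a=a_0$ and $b=b_0$. It is
solvable of derived length at most three, and the $c_i$ are central.

Put $p=(1-b)/2$ and $q=(1+b)/2$. Letting $\Q\pi$ act by left multiplication,
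define an operator $A$ on $\ell^2(\pi)^5$ by
\begin{align*}
(A\xi)_0&=\xi_0-p(a\xi_1-\xi_4),\\
(A\xi)_1&=\xi_1-2t(q\xi_1+pa\xi_0),\\
(A\xi)_2&=\xi_2-t(q\xi_2+p\xi_0),\\
(A\xi)_3&=\xi_3-t^{-1}(q\xi_3+pa\xi_2),\\
(A\xi)_4&=\xi_4-2t(q\xi_4+pa\xi_3).
\end{align*}
Then $2A$ has entries in $\Z\pi$. It commutes with right translations, and the
inversion of $\pi$ converts it to the convention of Section 1.

\smallskip
\emph{A recursion.} Write $\ell^2(\pi)=\bigoplus_kt^k\ell^2(B\times H)$, and denote
the components of $\xi$ by $\xi(k)$. Decompose $\ell^2(B\times H)$ over the
characters of the central subgroup generated by the $b_k$ and the $c_i$. Then
$(1-b_k)/2$ becomes a fair random bit $x_k$, and $c_i$ becomes a uniformly
distributed $n_i$-th root of unity $\chi_i$. All these variables are independent,
and the $a_k$ act unitarily on each fibre. In this model
$$
(t\xi)(k)=\xi(k-1),\qquad(p\xi)(k)=x_k\xi(k),\qquad(a\xi)(k)=a_k\xi(k).
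$$
Call $k$ a \emph{marker} if $x_k=1$. The distance between consecutive markers is a
\emph{gap}. Given that $0$ is a marker, the gaps are independent, and each equals
$i$ with probability $2^{-i}$.

Suppose $A\xi=(f,0,0,0,0)$, and let $k<l=k+i$ be consecutive markers. The last
four equations give, in turn,
$$
\xi_1(l)=2^ia_k\xi_0(k),\quad\xi_2(l)=\xi_0(k),\quad\xi_3(k)=a_l\xi_0(k),\quad
\xi_4(l)=2^ia_ka_l\xi_0(k).
$$
The first equation becomes
\begin{equation}\label{rec}
\xi_0(l)=f(l)+2^i(1-\chi_i)\,a_la_k\,\xi_0(k).
\end{equation}
At all non-markers, $\xi_0=f$.

\smallskip
\emph{Small singular values.} Let $\Omega_j$ be the event that $\chi_j=1$ and
$\chi_i\ne1$ for all $i\ne j$. It has probability at least $\kappa/n_j$. It
defines a central projection $z_j$ in the von Neumann algebra of $\pi$. On
$\Omega_j$ the coefficient $2^i(1-\chi_i)$ in (\ref{rec}) vanishes for $i=j$. For
$i\ne j$ its modulus is at least $2^i\cdot4/n_i\ge4$.

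Almost surely, gaps equal to $j$ occur arbitrarily far to the left. So on
$\Omega_j$ the equation $A\xi=0$ forces $\xi_0=0$, and then $\xi=0$. Thus $A$ is
injective on $z_j\ell^2(\pi)^5$.

Let $e_j\le z_j$ be the projection defined by the following event: $\Omega_j$
occurs, $0$ is a marker, the gap before it equals $j$, and the next $2^j$ gaps
differ from $j$. Then
$$
\Tr_\pi e_j\ge\frac\kappa{n_j}\cdot\frac12\cdot2^{-j}(1-2^{-j})^{2^j}
\ge\frac{\kappa\,2^{-j-3}}{n_j}.
$$
Let $\mathcal H_j$ consist of the $\xi\in z_j\ell^2(\pi)^5$ such that
$A\xi=(f,0,0,0,0)$ with $f\in e_j\ell^2(\pi)$. It is the kernel of an equivariant
map from a space of dimension $5\Tr_\pi z_j$ to one of dimension
$5\Tr_\pi z_j-\Tr_\pi e_j$. Hence $\dim_\pi\mathcal H_j\ge\Tr_\pi e_j$.

Let $\xi\in\mathcal H_j$ and work in one fibre. If $f(l)\ne0$, then $l$ is a marker
preceded by a gap $j$, so $\xi_0(l)=f(l)$. The next $2^j$ markers are preceded by
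gaps different from $j$, so $f$ vanishes there. By (\ref{rec}), at the last of
these markers $\xi_0$ has norm at least $4^{2^j}\|f(l)\|$. Different $l$ lead to
different last markers. Summing over $l$ and integrating, we get
$\|\xi\|\ge4^{2^j}\|A\xi\|$. Therefore $\|2A\xi\|^2\le\lambda_j\|\xi\|^2$ on
$\mathcal H_j$.

Let $F_A$ be the spectral density function of $(2A)^*(2A)$. Apply the variational
principle on the reducing subspace $z_j\ell^2(\pi)^5$, where there is no kernel.
It gives $F_A(\lambda_j)-F_A(0)\ge\Tr_\pi e_j$. For large $j$ and
$\lambda_j\le\lambda<\lambda_{j-1}$ we conclude that
\begin{equation}\label{low}
F_A(\lambda)-F_A(0)\ge\kappa\,2^{-j-3}\mu_j'\ge2^{-j}\mu_j
\ge\varphi(\lambda_{j-1})\ge\varphi(\lambda).
\end{equation}

\emph{The covering.} Attach five $2$-spheres at each vertex of the Cayley graph of
$\pi$. Every $\Z\pi$-combination of these spheres is a spherical class. So we can
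attach five free orbits of $3$-cells with boundary matrix $2A$. The quotient by
$\pi$ is a finite CW complex, and is homotopy equivalent to a finite simplicial
complex. Let $Y$ be the corresponding covering of the latter.

Spectral density functions of the differentials are homotopy invariant near zero,
up to a dilation of the variable (\cite{GS}, \cite[Theorem 2.19]{Lu}). So the
density function $F$ of $\Delta_3$ on $Y$ satisfies
$$
F(\lambda)-F(0)\ge F_A(\lambda/c)-F_A(0)
$$
for some $c>0$ and all small $\lambda$. Now carry out the construction for
$\varphi(\sqrt\lambda)$, which also satisfies (1). By (\ref{low}), the right side is
then at least $\varphi(\sqrt{\lambda/c})\ge\varphi(\lambda)$ for small $\lambda$.
\end{proof}

Grabowski stated his conjecture in \cite{Gr} for single elements of a group ring
and computable functions $g$. We obtain it without the computability assumption.

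\begin{corollary}
Let $g>0$ be any function with $g(\eps)\to0$ as $\eps\to0$. There are a finitely
generated amenable group $G$, a self-adjoint $S\in\Z G$ and a sequence
$\eps_i\to0$ such that the spectral measure of $S$ satisfies
$\mu_S((0,\eps_i))>g(\eps_i)/|\log\eps_i|$.
\end{corollary}

\begin{proof}
Choose $\eps_i\to0$ in $(0,1/2)$ with $\sum g(\eps_i)<\infty$. The function
$$
\varphi=\sum_i\frac{2g(\eps_i)}{|\log\eps_i|}\,\mathbf 1_{[\eps_i,1]}
$$
satisfies condition (1) of Theorem \ref{Cthm}. The algebra $M_5(\Q)$ is a direct
factor of the rational group algebra of the symmetric group $\Sigma_6$. Through a
fixed such embedding, an integer multiple of $2A$ becomes an element
$x\in\Z[\pi\times\Sigma_6]$. This changes the trace and the nonzero singular values
only by factors bounded above and below independently of $\varphi$. Apply
(\ref{low}) to a sufficiently large multiple of $\varphi(\sqrt\lambda)$, and take
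$S=x^*x$. Then $\mu_S((0,\lambda))\ge\varphi(\lambda)$ for all small $\lambda$.
Discard finitely many $\eps_i$.
\end{proof}

\end{document}
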